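# The cohomology of GL(n) over a number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cohomology of the adelic locally symmetric spaces of $\mathrm{GL}_n$ over any number field, in terms of cusp forms, for every level, every algebraic coefficient system and every degree. The summand with a given cuspidal support is computed by an explicit finite complex. Its differentials are switched on or off by the vanishing of central Rankin–Selberg $L$-values. As applications we compute $H^*(\mathrm{SL}_n(\mathbb Z),\mathbb Q)$ in the three degrees just below the Church–Farb–Putman range, answer a question of Brown, Chan, Galatius and Payne, and prove a conjecture of Ash, Gunnells and McConnell.

## 1. Introduction

### 1.1. Previous results

Horozov [Ho1] computed Euler characteristics of $\mathrm{GL}_n(\mathcal O_F)$ and its congruence subgroups. His aim was to understand the cohomology groups that occur in Goncharov's work on multiple polylogarithms. He also showed that these Euler characteristics vanish for $n>10$. Here we compute the cohomology itself.

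By Franke [F1], the cohomology is computed by automorphic forms. It splits according to cuspidal support [FS], and each summand is the abutment of a spectral sequence built from discrete spectra of Levi subgroups. The differentials were not known in general. To my knowledge, the best results are the following.

* Complete answers were known for $n=2$ [Ha], for regular highest weight [F1, LS], and for the summand containing the constants [F2]. Supports in maximal parabolic subgroups are studied in [FS, HR].
* For $\mathrm{SL}_3(\mathbb Z)$ with coefficients see [BHHM], and for $\mathrm{GL}_4(\mathbb Z)$ see [Ho2]. Voronoi complexes give $H^*(\mathrm{SL}_n(\mathbb Z),\mathbb Q)$ for $n\le7$ [EGS].
* Deng [De] recently proved the Church–Farb–Putman conjecture: $H^{\binom n2-i}(\mathrm{SL}_n(\mathbb Z),\mathbb Q)=0$ for $i\le n-2$. Lower bounds in the next degrees are given in [AMP, BCGP, BPP, PW].

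### 1.2. The main theorem

Let $F$ be a number field with $r_1$ real and $r_2$ complex places, and let $G=\mathrm{GL}_n$. Let $\mathfrak g$ be the Lie algebra of $G(F_\infty)$, and let $K$ be its standard maximal compact subgroup. For compact open $U\subset G(\mathbb A_f)$ put
$$Y_U=G(F)\backslash G(\mathbb A)/KU,\qquad D=\dim Y_U=r_1\tfrac{n(n+1)}2+r_2n^2 .$$
Let $V$ be the irreducible complex algebraic representation with highest weights $\lambda^\iota$, for $\iota:F\to\mathbb C$. Put $W_\iota=\{\lambda^\iota_j+\frac{n+1}2-j:1\le j\le n\}$. We compute the $G(\mathbb A_f)$-module $H^*(Y,V)=\varinjlim H^*(Y_U,V)$. We write $\times$ for normalized parabolic induction and $|\cdot|$ for $|\det|$.

**Supports.** A *support* is a set $\Pi=\{\pi_1,\dots,\pi_r\}$ of cuspidal automorphic representations $\pi_i$ of $\mathrm{GL}_{m_i}(\mathbb A)$ whose infinitesimal characters $W_\iota(\pi_i)$ partition $W_\iota$ for every $\iota$. We call $m_i$ the *rank* of $\pi_i$, and the elements of $W_\iota(\pi_i)$ its *weights*.

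The *exponent* $e_i$ is the real number for which $\pi_i|\cdot|^{-e_i}$ is unitary. It lies in $\frac12\mathbb Z$ (see (L4) below). Number the $\pi_i$ so that $e_1\le\dots\le e_r$, and put
$$d(\Pi)=\sum_i\Big(r_1\Big\lfloor\frac{m_i^2}4\Big\rfloor+r_2\binom{m_i}2\Big)+\sum_\iota\sum_{i<j}\#\{(a,b)\in W_\iota(\pi_i)\times W_\iota(\pi_j):a>b\}.$$

**Links and blocks.** A *link* is a pair $i<j$ with $\pi_j\cong\pi_i|\cdot|$. Let $\Delta$ be the set of links. For $\Theta\subset\Delta$, the *blocks* of $\Theta$ are the connected components of the graph on $\{1,\dots,r\}$ with edge set $\Theta$. The blocks of $\Delta$ are called *segments*. The *centre* $e(B)$ of a block is the mean of its exponents.

Let $\mathrm{Sp}(B)$ be the Speh representation, whose local components are the Langlands constituents of $\times_{i\in B}\pi_{i,v}$. List the blocks of $\Theta$ so that $e(B_1)\le\dots\le e(B_l)$, and put
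$$X_\Theta=\mathrm{Sp}(B_1)_f\times\dots\times\mathrm{Sp}(B_l)_f .$$
We shall see that $X_\Theta$ is canonically a submodule of $X_\emptyset$, and that $X_\Theta\subset X_{\Theta'}$ if $\Theta'\subset\Theta$.

**Central values.** A pair $i<j$ is *critical* if $e_j-e_i=\frac12$ and the central value $L(0,\pi_j\times\pi_i^\vee)$ of the completed $L$-function is zero. Let $\kappa(B,B')$ be the number of critical pairs joining two blocks. Put
$$\mu(\Theta)=\sum_{\{B,B'\}}\lfloor\kappa(B,B')/2\rfloor,$$
summed over unordered pairs of blocks of $\Theta$. This is a weakly increasing function of $\Theta$.

**Archimedean data.** Consider a segment whose members have rank $m$. Put $n_{\mathbb R}=r_1$ if $m$ is odd and $n_{\mathbb R}=0$ otherwise. Define $n_{\mathbb C}$ by $2n_{\mathbb C}+n_{\mathbb R}=m[F:\mathbb Q]$. For $m$ odd, $v$ real and $i$ in the segment, put
$$\varepsilon_v=\omega_{\pi_{i,v}}(-1)\,(-1)^{e_i+\frac{n+m}2-1+o_i},\qquad o_i=\#\{j:m_j\text{ odd},\ e_j>e_i\},\tag{1}$$
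where $\omega$ denotes the central character. This sign does not depend on $i$. Let $h$ be the number of real places with $\varepsilon_v=-1$, and put $h=0$ if $m$ is even.

Let $\Omega_k$ be the exterior algebra with $g_j$ generators of degree $2j-1$ for $1\le j\le k$, where
$$g_1=n_{\mathbb C}+n_{\mathbb R}-1,\qquad g_j=n_{\mathbb C}\ \ (j\text{ even}),\qquad g_j=n_{\mathbb C}+n_{\mathbb R}\ \ (j\ge3\text{ odd}).$$
If $h=0$, put $A_k=\Omega_k$. If $h>0$, put $A_k=0$ for odd $k$ and $A_k=\Omega_k\cdot\mathrm{Pf}_k$ for even $k$, where $\mathrm{Pf}_k$ is a symbol of degree $hk$. Define $\mathrm{res}:A_{k+l}\to A_k\otimes A_l$ multiplicatively by
$$\xi\mapsto\xi\otimes1+1\otimes\xi\ \text{ on generators},\qquad \mathrm{Pf}_{k+l}\mapsto\mathrm{Pf}_k\otimes\mathrm{Pf}_l .$$
Symbols absent from a factor are read as zero. Put $A_\Theta=\bigotimes_BA_{|B|}$, using for each block the data of its segment.

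**The complex.** Let
$$C_\Pi=\bigoplus_{\Theta\subset\Delta}A_\Theta\otimes X_\Theta,$$
with $A_\Theta^p\otimes X_\Theta$ in degree $p+r-|\Theta|$. For $\alpha\in\Theta$, the component of the differential from $\Theta$ to $\Theta\setminus\alpha$ is
$$\begin{cases}\pm\,\mathrm{res}\otimes\text{inclusion}&\text{if }\mu(\Theta\setminus\alpha)=\mu(\Theta),\\ 0&\text{otherwise,}\end{cases}$$
with the usual Koszul signs.

**Theorem A.** *For all $F$, $n$, $V$ and $q$ there is an isomorphism of $G(\mathbb A_f)$-modules*
$$H^{D-q}(Y,V)^\vee\;\cong\;\bigoplus_\Pi H^{q-d(\Pi)}(C_\Pi).$$

Thus, beyond the list of cusp forms, the only arithmetic input is whether certain central values vanish. Theorem D shows that this input is needed.

### 1.3. Consequences

Let $p_k(T)$ be the Poincaré polynomial of $\Omega_k$, with $p_0=1$. For a segment $S$ define polynomials $P^S_k(T)$ by
$$\sum_kP_k^Sz^k=\frac{1+Tz}{1-T\sum_{k\ge1}(p_k-p_{k-1})z^k}\qquad(h=0),$$
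$$\sum_kP_k^Sz^k=\frac{1+T^{2h+1}z^2}{1-T\sum_{k\ge2\text{ even}}(p_k-p_{k-2})T^{hk}z^k}\qquad(h>0).$$

**Theorem B.** *Let $U=\mathrm{GL}_n(\widehat{\mathcal O}_F)$. Only supports unramified at all finite places contribute to $\sum_q\dim H^{D-q}(Y_U,V)\,T^q$. Such a support with $\mu(\Delta)=0$ contributes $T^{d(\Pi)}\prod_SP^S_{|S|}(T)$.*

Define $t_n$ by $\sum t_nz^n=(1-z^3-z^5-z^7-\cdots)^{-1}$. This is the dimension in weight $n$ of the motivic multiple zeta values modulo $\zeta(2)$.

**Theorem C.** *For $n\ge3$,*
$$\dim H^{\binom n2-i}(\mathrm{SL}_n(\mathbb Z),\mathbb Q)=\begin{cases}0&i\le n-2,\\ t_{n-1}&i=n-1,\\ t_n&i=n,\\ 0&i=n+1,\ n\ne6.\end{cases}$$
*Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties. Then $\bigoplus_gW_0H_c^{2g}(\mathcal A_g,\mathbb R)$ is the tensor algebra on the classes $\omega^5,\omega^9,\dots$ of [BCGP], and $W_0H_c^{2g+1}(\mathcal A_g)=0$ for all $g$.*

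The first line is Deng's theorem. The statement about the tensor algebra answers [BCGP, Question 1.17]. Injectivity was proved in [BPP], and surjectivity is new.

For a prime $p$, let $\Gamma_0^{(n)}(p)\subset\mathrm{SL}_n(\mathbb Z)$ consist of the matrices with last row $(0,\dots,0,*)$ modulo $p$.

**Theorem D.** *The non-cuspidal part of $H^5(\Gamma_0^{(4)}(p),\mathbb C)$ has dimension*
$$2\dim S_2(\Gamma_0(p))+2\dim H^3_{\rm cusp}(\Gamma_0^{(3)}(p),\mathbb C)+\#\{\text{newforms }f\in S_4(\Gamma_0(p)):L(f,2)=0\}.$$

Each form contributes with the Hecke eigenvalues of the corresponding support. This proves [AGM, Conjecture 1] and shows that the list given there is complete.

**Method.** Section 3 describes the dual of the space of automorphic forms as a lattice in a family of induced representations. Section 4 uses cohomological induction to replace the archimedean factors by degenerate principal series of a smaller group. Section 5 resolves the lattice and contracts the resulting complex. The resolution and the use of invariant forms on Levi subgroups are modelled on Franke's treatment of the constants [F2].

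## 2. Local preliminaries

Fix a support $\Pi$ and a place $v$. The letter $\delta$ denotes an essentially square-integrable representation of a general linear group over $F_v$, with exponent $e(\delta)$.

A product $\delta_1\times\dots\times\delta_l$ is *standard* if the exponents weakly decrease, and *costandard* if they weakly increase. Its composition factors do not depend on the order. The Langlands constituent $\mathcal L$ has multiplicity one. It is the only irreducible quotient of the standard module and the only irreducible submodule of the costandard module. We use four further known facts.

**(L1)** [MW1, I.1, I.10] Normalized intertwining operators satisfy the cocycle relation. The operator $\delta\times\delta'\to\delta'\times\delta$ is holomorphic in the twisting parameters where $e(\delta)-e(\delta')>-1$. Hence it is invertible where $|e(\delta)-e(\delta')|<1$. The operator from the standard to the costandard order has image $\mathcal L$.

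This has the following consequence.

$(*)$ *If an operator exchanges adjacent factors $\delta,\delta'$ of a product, with $e(\delta)-e(\delta')>-1$, then $\mathcal L$ is not a constituent of its kernel.*

Indeed, if $e(\delta)\le e(\delta')$ the operator is invertible. Otherwise it is one term in a holomorphic factorization of the operator from the standard to the costandard order.

**(L2)** [JS] Each $\pi_{i,v}$ is a product of $\delta$'s with $|e(\delta)-e_i|<\frac12$.

So for $e_j\ge e_i$, the normalized operator $\pi_{j,v}\times\pi_{i,v}\to\pi_{i,v}\times\pi_{j,v}$ is a product of operators as in $(*)$. Also, a product of some of the $\pi_{i,v}$ with weakly increasing (decreasing) $e_i$ is isomorphic to a costandard (standard) module.

**(L3)** [MW1, I.6.3, I.9]; see also [Ta, §8]. Let $v$ be finite. For unitary $\delta$, let $\mathrm{sp}(\delta;a,b)$ be the Langlands constituent of $\delta|\cdot|^a\times\delta|\cdot|^{a+1}\times\dots\times\delta|\cdot|^b$. Write $\mathrm{sp}(\delta;a,b)\ll\mathrm{sp}(\delta';a',b')$ if $a'\ge a+1$ and $b'\ge b+1$. A product of pairwise incomparable representations of this kind is irreducible, and hence independent of the order.

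**(L4)** Let $v$ be archimedean. By Clozel's purity lemma [Cl, Lemme 4.9], all factors $\delta$ of $\pi_{i,v}$ have exponent $e_i$. Each has a *pair* of weights $(a,b)$ with $a+b=2e_i$:

* At a complex place, $\delta=z^a\bar z^b$.
* At a real place, $\delta$ is either a discrete series with infinitesimal character $a>b$, or a character with $a=b$. Since the weights are distinct, there is one character if $m_i$ is odd and none otherwise.

If $(a-a')(b-b')<0$, then $\delta|\cdot|^x\times\delta'|\cdot|^{x'}$ is irreducible for all small $x,x'$. This is classical for $\mathrm{GL}_2(\mathbb C)$ and is Speh's criterion over $\mathbb R$; see [SV, Mo].

In particular, if $r_1>0$, the members of odd rank have distinct exponents, all congruent modulo $\mathbb Z$. This is why (1) is constant along a segment.

For $\Theta\subset\Delta$ we define two total orders $\sigma_\Theta^\pm$ on $\{1,\dots,r\}$. Both list the blocks $B_1,\dots,B_l$ by weakly increasing centre. Inside each block, $\sigma_\Theta^+$ is increasing and $\sigma_\Theta^-$ is decreasing. For $\Theta=\emptyset$ we take the natural order.

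**Lemma 1.** *Let $v$ be archimedean and $x\in\mathbb C^r$ small. The product of the $\pi_{i,v}|\cdot|^{x_i}$ in the order $\sigma_\Theta^+$ is isomorphic to the costandard module. This remains true if the characters of $\mathbb R^\times$ among the factors are multiplied by signs.*

*Proof.* To sort the product we only exchange indices $i\in B$ and $j\in B'$ with $B\ne B'$, $e(B)\le e(B')$ and $e_i\ge e_j$. Take factors of $\pi_{i,v}$ and $\pi_{j,v}$ with pairs $(a,b)$ and $(a',b')$, and follow their twists as $i$ and $j$ run through $B$ and $B'$.

The integers $a-a'$ and $b-b'$ change in steps of one and never vanish, so each has constant sign. Their sum $2(e_i-e_j)$ takes a value $\ge0$ and has mean $\le0$. So the signs are opposite, and the factors commute by (L4). ∎

**Lemma 2.** *At every place, $\mathrm{Sp}(B_1)_v\times\dots\times\mathrm{Sp}(B_l)_v$ embeds in $\pi_{1,v}\times\dots\times\pi_{r,v}$, uniquely up to a scalar. In particular, $\mathcal L$ is its only irreducible submodule.*

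*Proof.* Uniqueness holds because the target has socle $\mathcal L$, which has multiplicity one. For archimedean $v$, existence follows from Lemma 1.

Let $v$ be finite. We claim that a product $\rho_1\times\dots\times\rho_k$ of representations as in (L3) embeds in the costandard module, provided there are no $i<j$ with $\rho_j\ll\rho_i$.

Choose a factor $\mathrm{sp}(\delta;a,b)$ with $a$ minimal, and with $b$ minimal subject to this. It is incomparable with all earlier factors, so we may move it to the front. It embeds in $\delta|\cdot|^a\times\mathrm{sp}(\delta;a+1,b)$, the second term being absent if $a=b$. By our choice, no other factor is $\ll\mathrm{sp}(\delta;a+1,b)$. Since $a$ is the least exponent, the claim follows by induction on the number of $\delta$'s.

By (L2), (L3) and the claim, $\mathrm{Sp}(B)_v$ is a product of representations $\mathrm{sp}(\delta;a,b)$ with $|\frac{a+b}2-e(B)|<\frac12$. The relation $\ll$ forces the midpoints $\frac{a+b}2$ to differ by at least $1$. So the claim applies to the product in the lemma. ∎

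## 3. The space of automorphic forms

Let $R$ be the ring of convergent power series in $x_1,\dots,x_r$, with maximal ideal $\mathfrak m$. For a link $\alpha=(i<j)$ put $x_\alpha=x_j-x_i$. For $\Theta\subset\Delta$ put
$$x^\Theta=\prod_{\alpha\in\Theta}x_\alpha,\qquad R_\Theta=R/(x_\alpha:\alpha\in\Theta),\qquad M|_\Theta=M\otimes_RR_\Theta .$$
The ring $R_\Theta$ has one coordinate $x_B$ for each block.

For a total order $\sigma$, let $J^\sigma$ be the product of the $\pi_i|\cdot|^{x_i}$ in that order. In the compact model it is a $(\mathfrak g,K)\times G(\mathbb A_f)$-module over $R$. The $K$-isotypic parts of its $U$-invariants are free of finite rank. All commutative algebra below, including duality, is applied to these pieces. Write $J=J_\infty\otimes_RJ_f$ for the natural order.

Say that $\sigma$ *reverses* a pair $i<j$ if $j$ precedes $i$. Let $\mathrm{rev}(\sigma)$ be the set of reversed links. The global intertwining operator $J^\sigma\to J$ is
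$$M_\sigma=N_\sigma\prod_{i<j\text{ reversed}}\frac{L(x_j-x_i,\pi_j\times\pi_i^\vee)}{\epsilon(x_j-x_i,\pi_j\times\pi_i^\vee)\,L(1+x_j-x_i,\pi_j\times\pi_i^\vee)} .$$
Here $N_\sigma$ is the product of the local normalized operators. It is holomorphic at $0$ by (L1) and (L2).

For unitary cuspidal $\pi,\pi'$, the completed function $L(s,\pi\times\pi'^\vee)$ has no zeros outside $0<\mathrm{Re}\,s<1$. Its only real poles are simple poles at $0$ and $1$, present exactly when $\pi\cong\pi'$ [JS, Sh, MW1]. The $\pi_i$ are pairwise distinct. So the factor of a pair is a unit of $R$, with two exceptions. A link gives a simple pole, and a critical pair gives a zero of some order $\nu_{ij}>0$.

Let $m_\sigma=\prod(x_j-x_i)^{\nu_{ij}}$, the product over the reversed critical pairs. Then $x^\Delta M_\sigma$ is holomorphic, and we define
$$\mathcal S=\mathcal S_\Pi=\sum_\sigma x^\Delta M_\sigma(J^\sigma)=\sum_\sigma m_\sigma\,x^{\Delta\setminus\mathrm{rev}(\sigma)}N_\sigma(J^\sigma)\ \subset J.$$

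Let $\mathcal D=\varinjlim(R/\mathfrak m^k)^*$ be the module of distributions supported at $0$. The Matlis duality functor $\mathrm{Hom}_R(-,\mathcal D)$ is exact. Let $E$ be $V$ twisted by the orientation character, which is $\mathrm{sgn}(\det)^{n-1}$ at each real place.

**Proposition 3.** $H^{D-q}(Y,V)\cong\bigoplus_\Pi\mathrm{Hom}_R\big(\mathrm{Ext}^q_{\mathfrak g,K}(E,\mathcal S_\Pi),\mathcal D\big)$.

*Proof.* Let $\check J^\sigma$ be the contragredient family of $J^\sigma$. The exponents of $\check J$ are dominant. Let $\mathrm{Eis}(f,x)$ be the Eisenstein series of $f\in\check J$. The cuspidal components of its constant terms are the $M_\sigma^tf\in\check J^\sigma$. Hence $x^\Delta\mathrm{Eis}(f,x)$ is holomorphic at $0$ [MW2, I.4.10, II.1.7–8].

Let $\mathscr A_\Pi$ be the span of the Taylor coefficients of these functions. It is the image of the equivariant map
$$\check J\otimes_R\mathcal D\to\{\text{automorphic forms}\},\qquad f\otimes\partial\mapsto\partial\big(x^\Delta\mathrm{Eis}(f,x)\big).\tag2$$
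By [F1, Theorem 18] and [FS, Theorem 1.4],
$$H^*(Y,V)=\bigoplus_\Pi H^*(\mathfrak g,K;\mathscr A_\Pi\otimes V).$$
Those papers divide by the central $\mathbb R_{>0}$. Restoring it adds polynomials in $\log|\det|$, whose de Rham complex has cohomology $\mathbb C$ in degree zero.

An automorphic form vanishes if and only if all cuspidal components of its constant terms vanish [MW2, I.3.7]. Distinct orders $\sigma$ give distinct cuspidal data, so their terms cannot cancel. Differentiating sections of $\check J^\sigma$ in $x$ multiplies them by polynomials in the Iwasawa height, and this embeds $\check J^\sigma\otimes\mathcal D$ in a space of functions. Thus (2) has the same kernel as
$$(x^\Delta M^t_\sigma)_\sigma:\check J\otimes\mathcal D\to\bigoplus_\sigma\check J^\sigma\otimes\mathcal D .$$
This map is Matlis dual to the map $\bigoplus J^\sigma\to J$ with image $\mathcal S$. Therefore $\mathscr A_\Pi\cong\mathrm{Hom}_R(\mathcal S,\mathcal D)$. Poincaré duality for relative Lie algebra cochains [BW, Ch. I] finishes the proof. ∎

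Let $J_\Theta$ be the image of $N_{\sigma_\Theta^-}$ in $J|_\Theta$. It factors as $J_{\Theta,\infty}\otimes J_{\Theta,f}$. The next lemma holds for each factor, with the same proof.

**Lemma 4.** *The module $J_\Theta$ is an $R_\Theta$-direct summand of $J|_\Theta$, isomorphic to $\mathrm{Sp}(B_1)|\cdot|^{x_{B_1}}\times\dots\times\mathrm{Sp}(B_l)|\cdot|^{x_{B_l}}$. If $\mathrm{rev}(\sigma)\supset\Theta$, the image of $N_\sigma$ in $J|_\Theta$ lies in $J_\Theta$.*

*Proof.* Factor $N_{\sigma_\Theta^-}$ through $J^{\sigma_\Theta^+}$. Over $R_\Theta$, the first map reverses each block from standard to costandard order. So its image is the stated product of Speh representations.

By Lemma 2 and $(*)$, the second map is injective on this product modulo $\mathfrak m$. A map of finite free modules over a local ring that is injective modulo the maximal ideal is split injective. This proves the first assertion.

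If $\mathrm{rev}(\sigma)\supset\Theta$, then $\sigma$ and $\sigma_\Theta^-$ agree on each block. The normalized operator between them is therefore a product of operators, each meromorphic in one variable $x_i-x_j$ with $i,j$ in different blocks. On a given isotypic part, it becomes holomorphic after multiplication by a product $y$ of such variables. So $y$ times the image of $N_\sigma$ lies in $J_\Theta$. Since $y\neq0$ in $R_\Theta$ and $J_\Theta$ is a summand, we may cancel $y$. ∎

In particular, $J_\Theta\subset J_{\Theta'}|_\Theta$ for $\Theta'\subset\Theta$. Reducing the finite parts modulo $\mathfrak m$ gives the inclusions $X_\Theta\subset X_{\Theta'}$.

By the functional equation, the order of the central zero is the same number $\nu$ for all pairs with $|e_i-e_j|=\frac12$ joining two given segments. Define
$$c_\Theta=\prod_{\{B,B'\}}(x_B-x_{B'})^{\nu\lfloor\kappa(B,B')/2\rfloor}\in R_\Theta .$$
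Only blocks in different segments occur, and we fix the signs by ordering the segments. Thus $c_\emptyset=1$, and $c_\Theta$ stays nonzero in $R_\Delta$. For $\alpha\in\Theta$ put $\gamma_{\Theta,\alpha}=c_\Theta/(c_{\Theta\setminus\alpha}|_\Theta)$. Superadditivity of the floor function gives
$$\gamma_{\Theta,\alpha}=1\ \text{ if }\mu(\Theta\setminus\alpha)=\mu(\Theta),\qquad\gamma_{\Theta,\alpha}\in\mathfrak mR_\Theta\ \text{ otherwise}.\tag3$$

**Lemma 5.** *If $\mathrm{rev}(\sigma)\supset\Theta$, then $c_\Theta$ divides $m_\sigma|_\Theta$. For $\sigma=\sigma_\Theta^-$ we have $\mathrm{rev}(\sigma)=\Theta$ and $m_\sigma|_\Theta=\pm c_\Theta$.*

*Proof.* The $\kappa$ critical pairs joining $B$ and $B'$ form a path. Its vertices lie alternately in $B$ and $B'$, and their exponents increase in steps of $\frac12$. The outer ends of two consecutive edges form a link in $\Theta$, so $\sigma$ reverses at least one of the two edges. Hence $\sigma$ reverses at least $\lfloor\kappa/2\rfloor$ edges.

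Now let $\sigma=\sigma_\Theta^-$. Clearly $\mathrm{rev}(\sigma)=\Theta$. Suppose $B$ precedes $B'$. The reversed edges are those with upper end in $B$, and they alternate along the path. There are $\lfloor\kappa/2\rfloor$ of them, unless the path starts in $B'$ and ends in $B$. In that case the least and greatest exponents of $B$ exceed those of $B'$ respectively. This contradicts $e(B)\le e(B')$. ∎

**Proposition 6.** $\mathcal S=\{f\in J:\ f|_\Theta\in c_\Theta J_\Theta\text{ for all }\Theta\subset\Delta\}$.

*Proof.* The $\sigma$-term of $\mathcal S$ restricts to zero over $R_\Theta$ unless $\Theta\subset\mathrm{rev}(\sigma)$. In that case it restricts into $c_\Theta J_\Theta$, by Lemmas 4 and 5. This gives one inclusion.

Conversely, let $f\ne0$ lie in the right side. List the subsets of $\Delta$ by decreasing cardinality, and let $\Theta$ be the first with $f|_\Theta\ne0$. Write $f|_\Theta=c_\Theta g$ with $g\in J_\Theta$.

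For $\alpha\notin\Theta$ we have $f|_{\Theta\cup\alpha}=0$, so $x_\alpha$ divides $g$. As $J_\Theta$ is a summand, $g\in x^{\Delta\setminus\Theta}J_\Theta$. By Lemma 5, the $\sigma_\Theta^-$-term of $\mathcal S$ contains an $f'$ with $f'|_\Theta=f|_\Theta$. Moreover $f'|_{\Theta'}=0$ unless $\Theta'\subset\Theta$.

Replace $f$ by $f-f'$ and continue down the list. After the last subset $\emptyset$, the remainder is zero. ∎

## 4. Transfer at the archimedean places

Put
$$G'=\prod_{\text{segments }S}\mathrm{GL}_{|S|}(\mathbb C)^{n_{\mathbb C}}\times\mathrm{GL}_{|S|}(\mathbb R)^{n_{\mathbb R}},$$
with Lie algebra $\mathfrak g'$ and standard maximal compact subgroup $K'$. Rows are indexed by the elements of $S$ in increasing order. The real factors are indexed by the real places of $F$. Let $\eta$ be the character of $G'$ that is $\mathrm{sgn}\det$ on the real factors with $\varepsilon_v=-1$ and trivial on all other factors.

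Each $\Theta$ defines a block upper triangular subgroup $Q_\Theta$, with Levi subgroup $G'_\Theta$ and $K'_\Theta=K'\cap G'_\Theta$. For $p\in Q_\Theta$, let $|p_B|$ be the product, over the factors, of the normalized absolute values of the determinants of the $B$-blocks. Let $\theta_B$ be the differential of $\log|p_B|$.

Let $I_\Theta$ be the family over $R_\Theta$ of $K'$-finite functions on $G'$ satisfying
$$f(pg)=\prod_B|p_B|^{x_B}f(g).$$
Put $I=I_\emptyset$. We have $I_\Theta\subset I_{\Theta'}|_\Theta$ for $\Theta'\subset\Theta$. We write $I_\Theta(x)$ and $J_\infty(x)$ for fibres at small $x$.

**Lemma 7.** *Let $M$ be an $R_\Theta$-module and $\chi$ a sign character of $G'$. Evaluation at $1$, followed by restriction to $\mathfrak g'_\Theta$, is a quasi-isomorphism*
$$C^*(\mathfrak g',K';I_\Theta\otimes M\otimes\chi)\to\big(\textstyle\bigwedge(\mathfrak g'_\Theta/\mathfrak k'_\Theta)^*\otimes\chi\big)^{K'_\Theta}\otimes M.$$
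*The differential on the right is multiplication by $\sum_Bx_B\theta_B$.*

*Proof.* Frobenius reciprocity identifies the source with $C^*(\mathfrak q_\Theta,K'_\Theta;M\otimes\chi)$. Choose a real central element of $\mathfrak g'_\Theta$ with positive eigenvalues on the nilradical. It acts null-homotopically on this complex, and it acts on $M$ by an element of $\mathfrak m$.

Split the complex by the eigenvalues of this element on forms. On a piece with nonzero eigenvalue it acts invertibly, so that piece is acyclic. The remaining piece is $C^*(\mathfrak g'_\Theta,K'_\Theta;M\otimes\chi)$. Its differential is as stated because $(\mathfrak g'_\Theta,\mathfrak k'_\Theta)$ is a symmetric pair. ∎

Let $\mathcal C$ be the category of $(\mathfrak g',K')$-modules over $R$ that are subquotients of finite sums of sign twists of $I$.

**Proposition 8.** *There is an exact $R$-linear functor $\Phi$ from $\mathcal C$ to $(\mathfrak g,K)$-modules over $R$ with the following properties.*

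(a) *There is an isomorphism $\Phi(I)\cong J_\infty$ that carries each $\Phi(I_\Theta)$ onto $J_{\Theta,\infty}$.*

(b) *$\mathrm{Ext}^q_{\mathfrak g,K}(E,\Phi Z)\cong H^{q-d(\Pi)}(\mathfrak g',K';Z\otimes\eta)$, naturally in $Z$.*

We use the standard properties of cohomological induction from a $\theta$-stable parabolic $\mathfrak l+\mathfrak u$ with Levi subgroup $L$. See [V1, Theorem 8.2.4], [KV, Chapters V, VIII, XI] and, for $\mathrm{GL}_n(\mathbb R)$, [V2]. An infinitesimal character $\lambda$ is *good* if $\lambda+\rho(\mathfrak u)$ has positive real part on the coroots of $\mathfrak u$. On modules of finite length in the good range, the following hold.

* The derived functors vanish outside degree $\dim(\mathfrak u\cap\mathfrak k)$.
* In that degree, irreducible modules go to irreducible modules.
* Costandard modules go to costandard modules. After a twist by a fixed character of $L$, a factor $z^a\bar z^b$ becomes the discrete series with pair $(a,b)$, and a character of $\mathbb R^\times$ is unchanged.

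*Proof. Construction.* Fix a segment $S$ of length $k$ and rank $m$, and an archimedean place $v$. Let $(a_l,b_l)$ be the pairs of the factors of $\pi_{i,v}|\cdot|^{e(S)-e_i}$. This representation does not depend on $i\in S$.

If $v$ is complex, regard $\mathrm{GL}_k(\mathbb C)^m$ as a Levi subgroup of $\mathrm{GL}_{km}(\mathbb C)$. Twist the $l$-th factor by $\det^{a_l}\overline{\det}{}^{b_l}$ and induce parabolically. The $(S,v)$-part of $I(x)$ goes to a product of characters. Characters with different $l$ commute by (L4). Indeed, as in Lemma 1, $a-a'$ and $b-b'$ have constant signs, and their sum is zero for two factors of the same $\pi_{i,v}$.

If $v$ is real, the group $\mathrm{GL}_k(\mathbb C)^{\lfloor m/2\rfloor}\times\mathrm{GL}_k(\mathbb R)^{m-2\lfloor m/2\rfloor}$ is the Levi subgroup of a $\theta$-stable parabolic of $\mathrm{GL}_{km}(\mathbb R)$. The weights of $S$ form $m$ disjoint strings of $k$ consecutive numbers, placed symmetrically about $e(S)$. Choose the parabolic that puts these strings in decreasing order. Twist by the character that produces the pairs $(a_l,b_l)$ and the sign of the character factor, and induce cohomologically. For small $x$ we are in the good range.

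In both cases the $(S,v)$-part of $I(x)$ goes to $\times_{i\in S}\pi_{i,v}|\cdot|^{x_i}$, in increasing order. Do this for all $S$ and $v$, and then induce parabolically, ordering the segments by increasing centre. This defines $\Phi$. By Lemma 1,
$$\Phi(I(x))\cong J_\infty(x)\quad\text{for all small }x,\tag4$$
and this module is costandard.

*Families.* Each $K$-multiplicity space of the derived functors is the cohomology of a bounded complex, natural in $Z$, whose terms are finite sums of $K'$-multiplicity spaces of $Z$. The sums are finite because the central element defining the $\theta$-stable parabolic acts on $Z$ by a scalar.

For $Z\in\mathcal C$ this is a complex of finitely generated $R$-modules. Modulo each power of $\mathfrak m$ it is exact outside one fixed degree. Passing to the completion, which is faithfully flat, shows the same for the complex itself. So $\Phi$ is exact on $\mathcal C$. Being $R$-linear, it commutes with $|_\Theta$.

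For the holomorphic families $I_\Theta(x)$, the same construction gives complexes of vector bundles that are fibrewise exact outside one degree. So the $\Phi(I_\Theta(x))$ form a holomorphic family with germ $\Phi(I_\Theta)$.

*Proof of (a).* The lowest $K$-type $\tau$ of $J_\infty(x)$ is independent of $x$, has multiplicity one, and lies in the socle. So both sides of (4) have contragredients generated by $\tau^\vee$. Trivialize the two $\tau$-multiplicity line bundles, and normalize (4) to respect the trivializations.

Locally in $x$, each isotypic part of the contragredient families is spanned over the holomorphic functions by finitely many vectors $uw$, with $u\in U(\mathfrak g)$ and $w\in\tau^\vee$. The normalized isomorphism preserves these vectors. It is therefore holomorphic, and $\Phi(I)\cong J_\infty$.

Consider small $x$ with $x_\alpha=0$ for $\alpha\in\Theta$. For a dense set of such $x$, both $\Phi(I_\Theta(x))$ and $\times_B\mathrm{Sp}(B)_\infty|\cdot|^{x_B}$ are irreducible. This follows from generic irreducibility of parabolic induction [SV] and preservation of irreducibility in the good range. At complex places we also use that the product of the $m$ characters belonging to one block is unitarily induced up to a twist, hence irreducible.

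So for these $x$, both $\Phi(I_\Theta(x))$ and the fibre of $J_{\Theta,\infty}$ equal the socle of $J_\infty(x)$. Subbundles that agree on a dense set are equal.

*Proof of (b).* Each kind of induction has a Frobenius reciprocity spectral sequence, starting from $\mathrm{Ext}$ over the Levi subgroup out of the nilradical homology of $E$ [BW, Ch. III; KV, Theorem 5.120]. By Kostant's theorem, this homology is a sum of irreducible modules with distinct infinitesimal characters.

Only the summand matching the inducing module modulo $\mathfrak m$ contributes. For any other summand, some element of the centre of the enveloping algebra kills it and acts invertibly on the inducing module, by Nakayama's lemma.

After the twists, the surviving summand is an irreducible finite-dimensional $G'$-module with the infinitesimal character of the trivial module. So it is a sign character. This proves (b) with some integer $d_0$ in place of $d(\Pi)$ and some sign character $\eta_0$ in place of $\eta$.

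To find them, take $Z=I(0)\otimes\chi$ for a sign character $\chi$. By Lemma 7, the right side of (b) is nonzero only for $\chi=\eta_0$, and it then starts in degree $q=d_0$. By Lemma 1, $\Phi Z$ is the product $\delta_1\times\dots\times\delta_l$ of the factors of $\pi_{1,\infty},\dots,\pi_{r,\infty}$, with the signs of the real characters changed according to $\chi$.

Compute the left side from this product [BW, III.3.3]. The matching Kostant summand lies in degree equal to the number of pairs of weights $a>b$ with $a$ in an earlier factor than $b$, summed over $\iota$. Each discrete series of $\mathrm{GL}_2(\mathbb R)$ has cohomology starting in degree $1$. The total contribution from within $\pi_i$ is $\lfloor m_i^2/4\rfloor$ at a real place and $\binom{m_i}2$ at a complex place. Hence $d_0=d(\Pi)$.

Finally, let $\mathrm{sgn}^\epsilon|\cdot|^{e_i}$ be the character factor of $\pi_{i,v}$ at a real place, sitting in row $p$. The Kostant summand restricts to this $\mathrm{GL}_1(\mathbb R)$ as
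$$y\mapsto y^{e_i+\frac{n+1}2-p}\,\mathrm{sgn}(y)^{n-1}.$$
We have $n-p\equiv o_i\pmod 2$. Each discrete series factor of $\pi_{i,v}$ has $a-b$ even, hence central sign $-1$. So $(-1)^\epsilon=\omega_{\pi_{i,v}}(-1)(-1)^{(m_i-1)/2}$. The two characters therefore agree at $-1$ exactly when $\varepsilon_v=1$. Hence $\eta_0=\eta$. ∎

## 5. Proof of Theorem A

Put $M_\Theta=I_\Theta\otimes_{R_\Theta}J_{\Theta,f}$ and
$$\mathcal S'=\ker\Big(M_\emptyset\to\bigoplus_\Theta(M_\emptyset|_\Theta)/c_\Theta M_\Theta\Big).$$
Apply $\Phi$ to $U$-invariants, for every $U$. Propositions 6 and 8(a) give $\Phi(\mathcal S')\cong\mathcal S$, compatibly with Hecke operators. So
$$\mathrm{Ext}^q_{\mathfrak g,K}(E,\mathcal S)\cong H^{q-d(\Pi)}(\mathfrak g',K';\mathcal S'\otimes\eta).\tag5$$
All maps below are $R$-linear and $G(\mathbb A_f)$-equivariant.

**Step 1: a resolution.** Introduce exterior variables $u_\alpha$ of degree one, for $\alpha\in\Delta$. Form
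$$\mathcal M=\bigoplus_{\Theta\subset\Xi\subset\Delta}M_\Theta|_\Xi\cdot\bigwedge_{\alpha\in\Xi\setminus\Theta}u_\alpha .$$
The differential has two kinds of components.

* For $\alpha\notin\Xi$: restriction to $M_\Theta|_{\Xi\cup\alpha}$, multiplied by $u_\alpha$.
* For $\alpha\in\Theta$: inclusion in $M_{\Theta\setminus\alpha}|_\Xi$, multiplied by $-\gamma_{\Theta,\alpha}u_\alpha$.

The underlying maps for distinct links commute, so this is a complex.

A zero-cocycle is a family $f_\Theta\in M_\Theta$ with $f_{\Theta\setminus\alpha}|_\Theta=\gamma_{\Theta,\alpha}f_\Theta$. Equivalently, $f_\emptyset|_\Theta=c_\Theta f_\Theta$ for all $\Theta$. Thus $H^0(\mathcal M)=\mathcal S'$.

Filter by $|\Theta|$. The graded piece for $\Theta$ is obtained from $\bigotimes_{\alpha\notin\Theta}(\mathbb C[x_\alpha]\to\mathbb Cu_\alpha)$ by tensoring with $M_\Theta$, which is flat over $\mathbb C[x_\alpha:\alpha\notin\Theta]$. It has no higher cohomology. So $\mathcal M$ resolves $\mathcal S'$.

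**Step 2: invariant forms.** Apply Lemma 7 to every term of $\mathcal M$. The inclusions $I_\Theta\subset I_{\Theta\setminus\alpha}|_\Theta$ become restriction of forms from $G'_\Theta$ to $G'_{\Theta\setminus\alpha}$.

Recall the invariant forms on the relevant symmetric spaces [GHV]. Let $X$ be the tautological Hermitian or symmetric matrix of one-forms.

* For $\mathrm{GL}_k(\mathbb C)/\mathrm U(k)$, they form the exterior algebra on $\mathrm{tr}X^{2j-1}$ for $1\le j\le k$.
* For $\mathrm{GL}_k(\mathbb R)/\mathrm O(k)$, the same holds with $j$ odd.
* The forms on which $\mathrm O(k)$ acts by $\det$ vanish for odd $k$. For even $k$ they are a free module over the invariants on $\mathrm{Pf}(X^2)$, which has degree $k$.

Traces with $j>k$ vanish. On block diagonal matrices, traces add and Pfaffians multiply.

In degree one, take as generators for a block the form $\theta_B$ and the differences of the forms $\mathrm{tr}X$ between the factors. Let $\mathrm{Pf}_k$ be the product of the Pfaffians of the $h$ factors on which $\eta$ is nontrivial. We obtain
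$$\big(\textstyle\bigwedge(\mathfrak g'_\Theta/\mathfrak k'_\Theta)^*\otimes\eta\big)^{K'_\Theta}=A_\Theta\otimes\bigwedge(\theta_B:B\text{ a block of }\Theta).$$
Restriction is $\mathrm{res}$ on the first factor. On the second it is the inclusion given by $\theta_B=\sum_{i\in B}\theta_i$.

Now change coordinates. For a segment $S$, let $y_S$ be the variable $x_i$ of its first element. For a link $\alpha=(i<j)$ in $S$, let $\phi_\alpha=\sum_{l\in S,\,l\ge j}\theta_l$. Then
$$\sum_ix_i\theta_i=\sum_Sy_S\theta_S+\sum_\alpha x_\alpha\phi_\alpha .\tag6$$
The $\theta_B$ span the same space as the $\theta_S$ together with the $\phi_\alpha$ for $\alpha\notin\Theta$. So $H^*(\mathfrak g',K';\mathcal S'\otimes\eta)$ is computed by
$$\mathcal K=\bigoplus_{\Theta\subset\Xi}A_\Theta\otimes\textstyle\bigwedge(\theta_S,\ \phi_\alpha:\alpha\notin\Theta)\otimes J_{\Theta,f}|_\Xi\cdot\bigwedge_{\alpha\in\Xi\setminus\Theta}u_\alpha .$$
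Its differential is that of Step 1 plus multiplication by (6).

**Step 3: contraction.** Let $\mathcal K'\subset\mathcal K$ consist of the terms with $\Xi=\Delta$ that involve no $\phi_\alpha$. It is a subcomplex, because all $x_\alpha$ vanish in $R_\Delta$. We claim that the inclusion is a quasi-isomorphism.

Filter again by $|\Theta|$. The graded piece of $\mathcal K$ for $\Theta$ is obtained by tensoring the flat module $A_\Theta\otimes J_{\Theta,f}$ with a tensor product of one-variable complexes. Each segment gives $\mathbb C[y_S]\to\mathbb C[y_S]\theta_S$. Each $\alpha\notin\Theta$ gives
$$\mathbb C[x_\alpha]\longrightarrow\mathbb C[x_\alpha]\phi_\alpha\oplus\mathbb Cu_\alpha\longrightarrow\mathbb Cu_\alpha\phi_\alpha,$$
where $f\mapsto x_\alpha f\phi_\alpha+f(0)u_\alpha$ and $g\phi_\alpha\mapsto g(0)u_\alpha\phi_\alpha$.

In $\mathcal K'$ this last complex is replaced by its subcomplex $\mathbb Cu_\alpha$. The quotient is $\mathbb C[x_\alpha]\xrightarrow{x_\alpha}\mathbb C[x_\alpha]\to\mathbb C$, which is acyclic. This proves the claim.

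Finally, $\mathcal K'$ is the tensor product of the Koszul complex of the coordinates $y_S$ of $R_\Delta$ with the complex of free $R_\Delta$-modules
$$\bigoplus_\Theta A_\Theta\otimes J_{\Theta,f}|_\Delta\cdot\textstyle\bigwedge_{\alpha\notin\Theta}u_\alpha .$$
The latter has differentials $\pm\gamma_{\Theta,\alpha}\,\mathrm{res}\otimes\text{inclusion}$. So $\mathcal K'$ maps quasi-isomorphically onto the reduction of this complex modulo $\mathfrak m$, shifted by the number $r-|\Delta|$ of segments. By (3), the result is $C_\Pi$.

By (5), $\mathrm{Ext}^q_{\mathfrak g,K}(E,\mathcal S)\cong H^{q-d(\Pi)}(C_\Pi)$. This module is killed by $\mathfrak m$, so its Matlis dual is its ordinary dual. Proposition 3 now gives Theorem A. ∎

## 6. Applications

### 6.1. Proof of Theorem B

The spaces $X_\Theta^U$ vanish unless all $\pi_i$ are unramified at the finite places. In that case they are lines, and the inclusions are isomorphisms. If $\mu(\Delta)=0$, then $\mu$ vanishes identically. So $C_\Pi^U$ is the tensor product over the segments of the complexes
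$$\mathcal B_k=\bigoplus_{k_1+\dots+k_l=k}A_{k_1}\otimes\dots\otimes A_{k_l}[-l],\qquad k=|S|.$$

Put $c=1$ if $h=0$, and $c=2$ otherwise. The duals $F_k=\Omega_k^*$ form an increasing chain of subalgebras of an exterior algebra, with $F_0=\mathbb C$. The complex $\mathcal B_k$ is dual to the weight $k$ part of the reduced bar complex of the Rees algebra
$$\mathcal R=\bigoplus_{j\ge0}F_{cj}w^j,$$
where $w$ is central of weight $c$ and degree $hc$.

Let $\mathfrak a$ be the augmentation ideal. For $i,j\ge1$ we have $F_{ci}F_{cj}\subset F_{c(i+j-1)}$. Hence $Q=\mathfrak a/w\mathcal R$ is a trivial module. The module $w\mathcal R$ is free, and $w\notin\mathfrak a^2$. The long exact sequence of $0\to w\mathcal R\to\mathfrak a\to Q\to0$ therefore gives
$$\mathrm{Tor}^{\mathcal R}_1(\mathbb C,\mathbb C)\cong\mathbb Cw\oplus Q,\qquad\mathrm{Tor}^{\mathcal R}_{i+1}(\mathbb C,\mathbb C)\cong Q\otimes\mathrm{Tor}^{\mathcal R}_i(\mathbb C,\mathbb C)\quad(i\ge1).$$
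Let $Q(T,z)$ be the Hilbert series of $Q$. The Poincaré series $P$ of the $\mathcal B_k$ satisfies $P=1+T^{hc+1}z^c+TQ(T,z)P$. This is the stated formula. ∎

### 6.2. Level one over $\mathbb Q$

For a segment of characters over $\mathbb Q$, write $P_k^+$ when $h=0$ and $P_k^-$ when $h=1$. Here $p_k=\prod(1+T^{2j-1})$, over odd $j$ with $3\le j\le k$, and
$$\sum P_k^+z^k=\frac{1+Tz}{1-\sum_{k\ge3\text{ odd}}T^{2k}p_{k-1}z^k},\qquad\sum P_k^-z^k=\frac{1+T^3z^2}{1-\sum_{k\ge4\text{ even}}T^{3k-2}p_{k-2}z^k}.\tag7$$
These two series describe the summand studied in [F2].

Call a member of $\Pi$ *large* if its rank is at least $2$. Its *arcs* are the intervals $[b,a]$ given by its discrete series factors. By Chenevier–Lannes [CL, Theorem F], a large member of level one whose longest arc has length at most $22$ is a twist of one of
$$\Delta_{11},\ \Delta_{15},\ \Delta_{17},\ \Delta_{19},\ \Delta_{21},\ \Delta_{19,7},\ \Delta_{21,5},\ \Delta_{21,9},\ \Delta_{21,13},\ \mathrm{Sym}^2\Delta_{11}.$$
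The first five have rank $2$ and the next four have rank $4$, with arc lengths given by the subscripts. The last has rank $3$ and one arc, of length $22$. The central value of $\Delta_{11}$ is nonzero, because the weight $12$ cusp form is positive on the imaginary axis.

The cohomology of $\mathrm{SL}_n(\mathbb Z)$ is the sum of those of $\mathrm{GL}_n(\mathbb Z)$ with $V=1$ and $V=\det$. In both cases the weights are $n$ consecutive numbers, and passing from one case to the other changes all the signs (1). The list above therefore gives all supports for $n\le23$.

For example, put $b_n=\sum_q\dim H^{D-q}(\mathrm{SL}_n(\mathbb Z),\mathbb C)\,T^q$. Then $b_n=P_n^++P_n^-$ for $n\le11$, while
$$b_{12}=P_{12}^++P_{12}^-+T^{12}(P_{10}^++P_{10}^-),\qquad b_{13}=P_{13}^++2T^{13}P_{10}^-+T^{25}P_9^+ .$$
Both vanish at $T=-1$, as Horozov's theorem requires.

As a second example, take Goncharov's coefficients $V=\mathrm{Sym}^k\otimes\det^{n-1}$, with $2\le n\le12$ and $k\ge n$ even. The top weight belongs to a character or to a modular form. All other members are characters, and there are no critical pairs. Theorem B gives
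$$\sum_q\dim H^{D-q}(\mathrm{GL}_n(\mathbb Z),V)\,T^q=TP^+_{n-1}+\sum_{j=0}^{n-2}\dim S_{k+n-j}(\mathrm{SL}_2(\mathbb Z))\;T^{n-j}P^-_{n-2-j}P_j^+ .$$
For $n=4$ this is Horozov's 2014 computation [Ho2].

### 6.3. Proof of Theorem C

The next lemma combines the list of [CL] with a count of weights, an idea also used in [De].

**Lemma 9.** *Let $F=\mathbb Q$, $U=\mathrm{GL}_n(\widehat{\mathbb Z})$ and $V\in\{1,\det\}$. A support with a large member contributes only in degrees $q\ge2n+2$.*

*Proof.* In this proof $S$ runs over the segments of characters.

*A bound for $C_\Pi$.* Call a link of characters *marked* if its midpoint is the exponent of a large member with vanishing central value. That member has even rank, is not a twist of $\Delta_{11}$, and marks at most one link. Let $k_S$ be the number of marked links in $S$.

Removing an unmarked link of characters from $\Theta$ does not change $\mu$. Indeed, a change requires a block that has critical pairs with both halves, and such a block has a member at the midpoint.

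By (7), $\mathcal B_k$ has cohomology only in degrees $\ge2k-1$. Suppose we prescribe, for $j$ of its links, whether they lie in $\Theta$. We claim that the resulting subquotient has cohomology only in degrees $\ge2k-1-2j$. Use induction on $j$. Excluding a link gives a tensor product of two such complexes, with cohomology in degrees $\ge2k-2j$. Including the link gives the quotient of the complex with $j-1$ prescriptions by that tensor product. The claim follows.

Filter $C_\Pi^U$ by the number of links in $\Theta$ other than unmarked links of characters. The large members contribute degree at least $1$. So a contributing degree satisfies
$$q-d(\Pi)\ge1+\sum_S(2|S|-1-2k_S).$$

*A bound for $d(\Pi)$.* For large $\pi$ of rank $m$, let $i(\pi)$ count the pairs consisting of an arc of $\pi$ and a weight inside it that does not belong to $\pi$. Let $a_S$ be the number of arcs containing $S$.

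A character inside an arc of another member adds $1$ to $d(\Pi)$ and gives one such pair. Two overlapping arcs of different members add at least $1$ and give two such pairs. Hence
$$q-2n\ \ge\ 1+\sum_{\pi\text{ large}}\Big(\Big\lfloor\frac{m^2}4\Big\rfloor+\frac{i(\pi)}2-2m\Big)+\sum_S\Big(\frac{a_S|S|}2-1\Big)-2\sum_Sk_S .$$

*Distributing the negative terms.* Charge $2$ for each marked link to a member that marks it.

The term $a_S|S|/2-1$ is negative only if $a_S=0$, when it is $-1$, or if $a_S=|S|=1$, when it is $-\frac12$. If $S$ contains the top weight, cancel this against the leading $1$. Otherwise charge it to the large member that owns the weight just above $S$.

If $a_S=0$, that weight is the lowest weight of its owner. If $a_S=1$, it is the lowest, second lowest or highest. So these charges total at most $\frac32$ for a member of rank $2$, and at most $2$ in general.

By [CL], the term of each large member after all charges is bounded below as follows.

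| member | $i(\pi)\ge$ | charges $\le$ | remainder $\ge$ |
|---|---|---|---|
| twist of $\Delta_{11}$ | $10$ | $3/2$ | $1/2$ |
| other rank $2$ | $14$ | $7/2$ | $1/2$ |
| rank $3$ | $20$ | $2$ | $4$ |
| rank $m\ge4$ | $24-m$ | $4$ | $\lfloor m^2/4\rfloor-5m/2+8\ge3/2$ |

Thus $q-2n\ge\frac32$, except possibly when there are at most two large members, all of rank $2$.

If there is one, its arc contains a segment with $|S|\ge10$, which adds at least $4$. If there are two, one arc contains at least $8$ characters, lying in at most $3$ segments. One of these has $|S|\ge3$ and adds at least $\frac12$. In every case $q-2n\ge\frac32$, so $q\geq 2n+2$. ∎

The degree $\binom n2-i$ corresponds to $q=n+i$. By Lemma 9, for $q\le2n+1$ the Betti number is the coefficient of $T^q$ in $P_n^++P_n^-$. Since $p_k=1+O(T^5)$, formula (7) gives
$$P_n^+=t_{n-1}T^{2n-1}+t_nT^{2n}+O(T^{2n+4}).$$
The only terms $T^qz^n$ of $\sum P_n^-z^n$ with $q\le2n+1$ are $1$, $T^3z^2$ and $T^{13}z^6$. This proves the formula in Theorem C.

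Write $Y_n$ for $Y_U$ at level one. By Poincaré duality, $H_c^q(Y_n,\mathbb C)$ corresponds to $V=\det^{n-1}$, for which the segment of length $n$ has $h=0$. Hence $\dim H_c^{2n}(Y_n)=t_n$ and $H_c^{2n+1}(Y_n)=0$. By [BCGP, §1.3],
$$\dim H_c^q(Y_g)=\dim W_0H_c^q(\mathcal A_g)+\dim W_0H_c^{q-1}(\mathcal A_{g-1}).$$
So $W_0H_c^{2g+1}(\mathcal A_g)=0$ and $\dim W_0H_c^{2g}(\mathcal A_g)\le t_g$. The tensor algebra has dimension $t_g$ in genus $g$, and it injects by [BPP]. It is therefore the whole space. ∎

### 6.4. Proof of Theorem D

Here $D=10$ and $q=5$. We sum over $V=1$ and $V=\det$, and translate the weights to $\{0,1,2,3\}$. Let $U\subset\mathrm{GL}_4(\widehat{\mathbb Z})$ be defined by the same congruence condition as $\Gamma_0^{(4)}(p)$.

By Mackey's formula, the $U$-invariants of a product are a sum over the choice of one factor. In each term that factor has invariants of type $\Gamma_0(p)$ and the others have level one. By [CL], all members of level one are characters. So all characters are unramified, and there is at most one large member. Such a member has conductor $p$, and then every $X_\Theta^U$ is a line. The non-cuspidal supports are as follows.

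* **Rank 3 and a character.** There are two positions, each with $d=2$. The two signs (1) are equal, so both are $+$ for exactly one $V$. The contribution is $T^2(T+T^2)T=T^4+T^5$. Each cusp form on $\mathrm{GL}_3$ thus gives two classes with $q=5$.
* **A weight 2 form with arc $[0,1]$ or $[2,3]$.** Here $d=1$, and each position contributes $T^2(P_2^++P_2^-)=T^5$.
* **A weight 2 form with arc $[1,2]$.** Here $d=1$ and there are no links. It contributes only to $q=4$.
* **A weight 4 form $f$.** Here $d=3$, and the two characters form a link. The sign $-$ contributes only to $q=7$. For the sign $+$, the complex consists of two lines, in degrees $q=5$ and $q=6$. We have $\mu(\emptyset)=0$, while $\mu(\Delta)=1$ if $L(f,2)=0$ and $\mu(\Delta)=0$ otherwise. So the lines survive exactly when $L(f,2)=0$.
* **Four characters.** Here $d=0$. For the sign $+$, the complex is zero in degree $5$. For the sign $-$, its degree $5$ term is the line $\mathrm{Pf}_4\otimes X_\Delta^U$, on which the differential is injective.

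Adding the contributions proves the theorem. ∎
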